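# Large-scale analyticity and a sharp Lipschitz criterion at arbitrarily rough boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kenig and Prange proved a large-scale Lipschitz estimate for periodic elliptic systems above a bumpy Lipschitz graph. We show that their estimate is the lowest-order case of a large-scale *analyticity* estimate, which needs no regularity or structure of the boundary and only measurable coefficients. For scalar equations we reach the optimal minimal scale and obtain a doubling inequality with polynomial constant. We also prove the Lipschitz estimate for systems under a Dini flatness condition with the sharp exponent, imposed at a single point.

## 1. Results

### Setting

Let $d\ge2$ and let $L=-\operatorname{div}(A\nabla)$ act on $\mathbb R^N$-valued functions. The tensor $A$ is real, measurable and $\mathbb Z^d$-periodic, with $|A|\le\Lambda$ and $A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$ for $\xi\in\mathbb R^{d\times N}$. No symmetry is assumed. Constants $C,c$, and those implicit in $\lesssim$, depend only on $d,N,\Lambda$. We work in the microscopic variable, so $R$ plays the role of $1/\varepsilon$ in [KP]. Put
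$$\|u\|_r=\Big(|B_r|^{-1}\int_{B_r}|u|^2\Big)^{1/2}.$$

Let $\Omega\subset\mathbb R^d$ be open, and extend elements of $H^1_0(\Omega)$ by zero. A *solution in $B_R$* is a function $u\in L^2(B_R)$ such that $\chi u\in H^1_0(\Omega)$ for all $\chi\in C_c^\infty(B_R)$ and $Lu=0$ in $\Omega\cap B_R$. A *global solution* is a solution in every $B_R$. Let $\mathcal H_m$ be the space of global solutions with $\|u\|_r=O(r^m)$ as $r\to\infty$.

We call $\Omega$ a *rough half-space* if, for some unit vector $n$,
$$\{x\cdot n>0\}\subset\Omega\subset\{x\cdot n>-1\}.$$
The direction $n$ may be irrational. The domains of [KP] have this form after a translation and an integer dilation.

### Previously known results

**Lipschitz estimates.** Extending [AL], Kenig and Prange [KP] proved
$$\|\nabla u\|_r\le C\|\nabla u\|_R\qquad(1\le r\le R)\tag{1.1}$$
above bounded Lipschitz graphs, for Hölder coefficients. Zhuge [Z] removed both smoothness assumptions. He requires instead a flatness modulus $\zeta$, valid at every boundary point, such that $\zeta^\alpha$ is Dini for some $\alpha<1/2$. This covers rough half-spaces. He remarks that the exponent may not be optimal. Dini conditions have also been treated for $C^{1,\mathrm{Dini}}$ domains [Le], and, by the maximum principle, for scalar nondivergence equations in Reifenberg domains [LXZ].

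**Higher order.** For the constant-coefficient Stokes system over bumpy John boundaries, $C^{1,\gamma}$ estimates are known without structure [HPZ]. The $C^{2,\gamma}$ estimates of [HPZ] and the estimates of all orders in [HZ] assume a periodic boundary. For random coefficients there is a $C^{1,\alpha}$ theory at flat or smooth boundaries [FR, BFJR].

**Analyticity and doubling.** For scalar equations in the interior, Armstrong, Kuusi and Smart [AKS1] proved large-scale analyticity down to the scale $Cm$. For symmetric $A$, they proved in [AKS2] that a doubling ratio $M$ propagates down to the scale $C\log M$ with constant $M^{C\log\log M}$. They left open whether $M^C$ is possible.

### New results

**Theorem 1 (analyticity at a rough boundary).** *Let $\Omega$ be a rough half-space and $m\ge0$ an integer. Set $\rho_m=m+1$ if $N=1$, and $\rho_m=C^{m+1}$ if $N\ge2$.*

*(a) For every solution $u$ in $B_R$ there is $\psi\in\mathcal H_m$ such that*
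$$\|u-\psi\|_r\le\Big(\frac{Cr}{R}\Big)^{m+1}\|u\|_R\qquad(\rho_m\le r\le R).\tag{1.2}$$

*(b) $\dim\mathcal H_m=N\binom{m+d-2}{d-1}$. Every global solution with $\liminf_{r\to\infty} r^{-m-1}\|u\|_r=0$ belongs to $\mathcal H_m$.*

The constant $C$ is independent of $m$ and $\Omega$. Since $\mathcal H_0=\{0\}$, the case $m=0$ gives (1.1) by the Caccioppoli and Poincaré inequalities. If $C$ is allowed to depend on $m$, then (1.2) holds for all $1\le r\le R$.

For an arbitrary open set $\Omega$, let $\beta(t)\in[0,1]$ be the infimum of all $b\ge0$ such that, for some unit vector $n$,
$$B_t\cap\{x\cdot n>bt\}\subset\Omega\cap B_t\subset\{x\cdot n>-bt\}.\tag{1.3}$$

**Theorem 2 (sharp Dini criterion).** *For every $N$, every open $\Omega$ and every solution $u$ in $B_R$,*
$$\|\nabla u\|_{r/2}+\frac{\|u\|_r}{r}\le C\exp\Big(C\int_r^R\beta(t)\frac{dt}t\Big)\frac{\|u\|_R}{R}\qquad(1\le r\le R).$$

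This replaces the exponent $\alpha<1/2$ of [Z] by $1$, and uses flatness at the origin only.

**Theorem 3 (doubling).** *Let $N=1$, and let $\Omega$ be a rough half-space or $\mathbb R^d$. There is $\vartheta=\vartheta(d,\Lambda)\in(0,1)$ such that, if $u$ is a solution in $B_R$ and $\|u\|_R\le M\|u\|_{\vartheta R}$ with $M\ge e$, then*
$$\|u\|_{2r}\le M^C\|u\|_r\qquad(C\log M\le r\le R/2).$$

For $\Omega=\mathbb R^d$ this answers the question from [AKS2]. To my knowledge, the boundary analyticity in Theorem 1 is new even for a flat boundary with irrational normal.

### Sharpness

*The scale $m+1$ in Theorem 1 cannot be replaced by $o(m)$.* Take $L=-\Delta$, $\Omega=\{x_d>-1,\ x_d\ne0\}$ and $u=e^{\pi x_1}\sin(\pi x_d)1_{\{-1<x_d<0\}}$. A sine expansion shows that every $\psi\in\mathcal H_m$ vanishes for $x_d<0$. So (1.2) with $1\le r\le R=m+1$ gives $c\le(Ce^\pi r/R)^{m+1}$, that is, $r\gtrsim m+1$. For systems I do not know the optimal scale.

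*In Theorem 2, $\beta$ cannot be replaced by $o(\beta)$.* A planar sector of opening $\pi+2\alpha$ has $\beta\le\alpha$. Its positive homogeneous harmonic function satisfies $\|u\|_r/r=(R/r)^{2\alpha/(\pi+2\alpha)}\|u\|_R/R$.

### Method

Theorems 1 and 3 follow from one weighted inequality, Theorem 4. Far from the origin it is proved by homogenization. At the remaining scales, for $N=1$, we prove a Carleman estimate valid for measurable periodic coefficients up to a rough boundary. Unlike the interior inequality of [Zha], it needs no growth condition on the function.

Several classical ideas enter: Bloch waves [CV], normalized as are the correctors in [AKS1]; Hörmander's commutator argument [H]; convexified logarithmic weights [KT]; and the boundary sign condition of [LR].

## 2. The weighted inequality

Rotate so that $n=e_d$, and let $H=\{x_d>0\}$. An unadorned $\|\cdot\|$ is the $L^2$ norm. Set
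$$a(v,z)=\int A\nabla v\cdot\nabla z,\qquad \langle x\rangle=\max(1,|x|),\qquad Dv=(\nabla v,\ v/\langle x\rangle).$$
With $\mathcal A_0=B_1$ and $\mathcal A_j=B_{2^j}\setminus B_{2^{j-1}}$, put
$$[F]_\infty=\sup_j\|F\|_{L^2(\mathcal A_j)},\qquad [F]_1=\sum_j\|F\|_{L^2(\mathcal A_j)}.$$
Write $v\in H^1_{0,\rm loc}(\Omega)$ if $\chi v\in H^1_0(\Omega)$ for all $\chi\in C_c^\infty(\mathbb R^d)$. We call $F\in L^2_{\rm loc}$ a *source* of such a $v$ if $a(v,z)=\int F\cdot Dz$ for all $z\in C_c^\infty(\Omega)$.

In a rough half-space, Hardy's inequality in $x_d$ gives $\|Dz\|\lesssim\|\nabla z\|$ on $H^1_0(\Omega)$. Hence
$$\|Dv\|\lesssim\|F\|\quad\text{for compactly supported }v.\tag{2.1}$$
Leibniz's rule gives the *cutoff rule*: if $|\chi|+\langle x\rangle|\nabla\chi|\lesssim1$, then $\chi v$ has a source bounded by
$$C\big(|F|1_{\operatorname{supp}\chi}+|Dv|1_{\operatorname{supp}\nabla\chi}\big).$$

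**Theorem 4.** *Let $v\in H^1_0(\Omega)$ have compact support and source $F$. Then*
$$[W\,Dv]_\infty\le C^{|s|+1}[WF]_1$$
*in each of the following cases.*

*(a) $\Omega$ is a rough half-space, $s\ge0$, and $W=\max(|x|,\rho(s))^s$. Here $\rho(s)=s+1$ if $N=1$, and $\rho(s)=C^{s+1}$ otherwise.*

*(b) $N=1$, $\Omega$ is a rough half-space or $\mathbb R^d$, $s\le-1$, $W=\langle x\rangle^s$, and $v=0$ on $B_{C|s|}$.*

Let $\bar L=-\operatorname{div}(\bar A\nabla)$ be the homogenized operator. A linear change of variables of bounded distortion changes these weights by at most $C^{|s|}$. So **in Sections 4–6, if $N=1$, we may and do assume $\bar L=-\Delta$**. The change of variables can be chosen to preserve $x_d$. The period lattice $\Gamma$ is then a bounded distortion of $\mathbb Z^d$.

## 3. Comparison with the flat problem

A *flat solution* is a solution for the pair $(\bar L,H)$. We use two standard facts, for $L$ and for its adjoint $L^*$.

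- Flat solutions in $B_1$ are analytic up to the boundary [MN]:
$$\sup_{H\cap B_{1/2}}|\nabla^kz|\le C^{k+1}k!\,\|z\|_1.\tag{3.1}$$
- There are periodic correctors $\Phi$ and flux correctors $\Sigma$, bounded in $H^1$ of a cell, with $(A+A\nabla\Phi-\bar A)_{ij}=\partial_k\Sigma_{kij}$ and $\Sigma_{kij}=-\Sigma_{ikj}$ [S].

Let $\Omega$ be a rough half-space. Put $\Pi=\{0<x_d<3\}$ and $U^+=\{x:\operatorname{dist}(x,U)<10\}$. Fix a smooth $\kappa(x_d)$ equal to $0$ for $x_d\le2$ and to $1$ for $x_d\ge3$. For $z\in H^1_{0,\rm loc}(H)$, let $q$ be the convolution of $\kappa\nabla z$ with a mollifier supported in $B_1$. As in [S], define
$$Tz=z+\Phi q\in H^1_{0,\rm loc}(\Omega).$$
Then
$$\|Tz-z\|_{H^1(U)}\lesssim\|\nabla z\|_{L^2(U^+)}.\tag{3.2}$$
Let $T^*$ denote the same construction for $L^*$.

**Lemma 5.** *Suppose in addition that $z\in H^2_{\rm loc}(\bar H)$. There is a field $E$ such that*
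$$a(Tz,v)=\int_H\bar Lz\cdot v+\int E\cdot\nabla v$$
*for all compactly supported $v\in H^1_0(\Omega)$, and, for all measurable $U$,*
$$\|E\|_{L^2(U)}\lesssim\|\nabla^2z\|_{L^2(U^+\cap H)}+\|\nabla z\|_{L^2(U^+\cap\Pi)}.$$

*Proof.* We have
$$A\nabla Tz=\bar A\nabla z+(A-\bar A)(\nabla z-q)+A\Phi\nabla q+(\operatorname{div}\Sigma)q.$$
By skew-symmetry, the last term contributes $-\int\Sigma_{kij}\partial_kq_j\partial_iv$. On each unit ball, $\sup|\nabla q|$ and $\|\nabla z-q\|$ are controlled by the $L^2$ norm of $|\nabla^2z|1_H+|\nabla z|1_\Pi$ on the doubled ball. This handles the last three terms. For the first,
$$\int\bar A\nabla z\cdot\nabla v=\int_H\bar Lz\cdot v-\int_H(1-\kappa)\bar Lz\cdot v+\int\bar A\nabla z\cdot\nabla((1-\kappa)v).$$
The error terms with undifferentiated $v$ have the form $\int_\Pi f\cdot v$. Since $v=0$ for $x_d<-1$, this equals $\int_{\{-1<x_d<3\}}\big(\int_{x_d}^3f1_\Pi\big)\cdot\partial_dv$, which has the required form. ∎

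**Lemma 6.** *If $u$ is a solution in $B_r$, $r\ge1$, there is a flat solution $\bar u$ in $B_{r/8}$ with*
$$\|u-\bar u\|_{r/8}\lesssim r^{-1}\|u\|_r+r^{(1-d)/2}\|\nabla u\|_{L^2(\Pi^+\cap B_{r/2})}\lesssim r^{-1/2}\|u\|_r.$$

*Proof.* For bounded $r$ take $\bar u=0$. Otherwise let $v=\chi u$, where $\chi=1$ on $B_{r/4}$ and $\operatorname{supp}\chi\subset B_{r/3}$. By (3.2) and Lax–Milgram, there is $\bar u\in\dot H^1_0(H)$ with
$$\int\bar A\nabla\bar u\cdot\nabla z=a(v,T^*z)\quad\text{for all }z\in\dot H^1_0(H).$$
The right side vanishes when $z$ is supported in $B_{r/8}$. So $\bar u$ is a flat solution there.

Given $g\in L^2(H\cap B_{r/8})$ with $\|g\|=1$, solve $\bar L^*z=g$ in $\dot H^1_0(H)$. Then $\|\nabla z\|\lesssim r$ and $\|\nabla^2z\|_{L^2(H)}\lesssim1$. The trace inequality gives $\|\nabla z\|_{L^2(\Pi)}\lesssim r^{1/2}$. Apply Lemma 5 for $L^*$, with $U=\Pi^+$ and with its complement:
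$$\Big|\int g\cdot(\bar u-v)\Big|\lesssim\|\nabla v\|+r^{1/2}\|\nabla v\|_{L^2(\Pi^+)}.$$
Poincaré's inequality in $x_d$ gives $\|v\|_{L^2(x_d<0)}\lesssim\|\nabla v\|$ and $\|\nabla v\|_{L^2(\Pi^+)}\lesssim\|\nabla u\|_{L^2(\Pi^+\cap B_{r/2})}$. Caccioppoli's inequality finishes the proof. ∎

## 4. The estimate far from the origin

In this section $(\Omega,s)$ is as in Theorem 4(a) or (b). If $\Omega=\mathbb R^d$, read $H=\mathbb R^d$, $\kappa=1$ and $\Pi=\emptyset$; Lemma 5 remains valid. Put $K_s=C(1+|s|)^2$ if $N=1$, and $K_s=C^{s+1}$ otherwise.

**Lemma 7.** *Let $g\in L^2(H)$ be supported in $\{R/2\le|x|\le R\}$. There is $z\in H^2_{\rm loc}(\bar H\setminus\{0\})$, vanishing on $\partial H$, such that $\bar L^*z=g$ and*
$$\sum_{i=0}^2\big\||x|^{i-1-s}\nabla^iz\big\|_{L^2(H\cap\{r<|x|<2r\})}\le K_s\big\||x|^{1-s}g\big\|\qquad\text{for all }r>0.$$

*Proof.* Scale to $R=1$ and put $\sigma=s+1-d/2$.

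*Case $N=1$.* If $H$ is a half-space, extend $g$ oddly. Put $t=\log|x|$, $Z=|x|^{-\sigma}z$ and $G=|x|^{2-\sigma}g$. On spherical harmonics of degree $k$, the equation reads
$$-(\partial_t+\sigma-k)(\partial_t+\sigma+k+d-2)Z_k=G_k.$$
Every operator $\partial_t-b$ with $b$ real has a fundamental solution bounded by $1$. By partial fractions, the product has one bounded by $2$, provided $2k+d-2\ge1$. The exception $d=2$, $k=0$ occurs only for $H=\mathbb R^d$. Then $\sigma\le-1$, and there is a fundamental solution bounded by $|t|e^{-|t|}$.

Convolving, we obtain
$$\sup_t\|Z(t)\|_{L^2(S^{d-1})}\le2\int\|G(t)\|_{L^2(S^{d-1})}\,dt\lesssim\||x|^{1-s}g\|.$$
This is the bound for $i=0$, and $z$ is odd when $g$ is. Interior $H^2$ estimates on balls of radius $|x|/(4+4|s|)$ give the bounds for $i=1,2$.

*Case $N\ge2$, so $s\ge0$.* Let $z_0\in\dot H^1_0(H)$ be the Lax–Milgram solution. Let $p$ be its Taylor polynomial at $0$ of degree $k=\max(\lfloor\sigma\rfloor,0)\le s$. Then $\bar L^*p=0$ and $p=0$ on $\partial H$; in particular $p=0$ if $k=0$. Take $z=z_0-p$.

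By (3.1), the quantity $C^{k+1}|x|^\sigma\|g\|$ bounds $|x|^i|\nabla^iz|$ for $|x|\le1/4$, and bounds $|x|^i|\nabla^ip|$ for $|x|\ge1/8$. The energy, Hardy and local $H^2$ estimates bound $|x|^{i-1}\nabla^iz_0$ by $C\|g\|$ in $L^2$ of each annulus with $r\ge1/8$. On these annuli $|x|^{-s}\le8^s$. ∎

**Proposition 8.** *Let $R_s=C(1+|s|)^3K_s^2$. If $v\in H^1_0(\Omega)$ has source $F$ and compact support in $\{|x|\ge R_s\}$, then*
$$[\,|x|^sDv]_\infty\le R_s[\,|x|^sF]_1.$$

*Proof.* Put $X=[\,|x|^sDv]_\infty<\infty$ and $Y=[\,|x|^sF]_1$. By the cutoff rule we may assume that $F$ has compact support in $\{|x|\ge R_s/2\}$. There $|x|^s$ varies by a bounded factor over distances at most $10$.

Take an annulus $\mathcal A_j$ meeting $\operatorname{supp}v$, and $g\in L^2(H\cap\mathcal A_j)$ with $\||x|^{1-s}g\|=1$. Let $z$ be given by Lemma 7, cut off inside $B_1$. By Lemma 5,
$$\int g\cdot v=\int F\cdot DT^*z-\int E\cdot\nabla v.$$
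The first term is $O(K_sY)$ by (3.2).

On an annulus of radius $r$, the function $|x|^{-s}\nabla z$ has $L^2$ norm $O(K_s)$, and its gradient in $H$ has norm $O((1+|s|)K_s/r)$. By the trace inequality, its norm on the part of the annulus in $\Pi$ is $O(K_s(1+|s|)^{1/2}r^{-1/2})$. The same bound therefore holds for $|x|^{-s}E$. Summing over dyadic $r\gtrsim R_s$ gives
$$\||x|^{s-1}v\|_{L^2(H\cap\mathcal A_j)}\lesssim K_s\big(Y+(1+|s|)^{1/2}R_s^{-1/2}X\big).$$
On $\mathcal A_j\setminus H$, Poincaré's inequality in $x_d$ gives the bound $CX/R_s$.

Testing the equation with $\chi^2|x|^{2s}v$, for dyadic cutoffs $\chi$, gives $X\lesssim(1+|s|)[\,|x|^{s-1}v]_\infty+Y$. The choice of $R_s$ lets us absorb $X$. ∎

**Proof of Theorem 4 when $N\ge2$ or $|s|$ is bounded.** For (a), take $\rho=C^{s+1}\ge2R_s$ and $W=\max(|x|,\rho)^s$. By (2.1), $\rho^s\|Dv\|\lesssim[WF]_1$. Apply Proposition 8 and the cutoff rule to $\chi v$, where $\chi=0$ on $B_{\rho/2}$ and $\chi=1$ outside $B_\rho$. This proves (a) for $N\ge2$.

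It also proves (a) for $N=1$ and bounded $s$, because the two choices of weight are then comparable. For bounded $|s|$, part (b) is Proposition 8. ∎

It remains to treat $N=1$ and large $|s|$. In that case $R_s\le C|s|^7$.

## 5. A Carleman estimate

Let $N=1$, $A_\varepsilon=A(\cdot/\varepsilon)$ and $\Omega_\varepsilon=\varepsilon\Omega$. Let $a_\varepsilon$ and $L_\varepsilon$ be the corresponding form and operator. All pairings and dot products are complex bilinear, and $\hat w(\xi)=\int we^{-i\xi\cdot x}dx$. For a real vector field $V$ with $|V|\lesssim1$, set
$$\langle P_Vw,z\rangle=\int A_\varepsilon(\nabla w-Vw)\cdot(\nabla z+Vz).$$
Thus $P_{\nabla\varphi}=e^\varphi L_\varepsilon e^{-\varphi}$.

Let $0<h,\gamma\le1$ and $\ell=h^{-2/3}$. For a compactly supported $w$, consider two hypotheses on a weight $\varphi$.

**(H1)** Within distance $\ell$ of $\operatorname{supp}w$, we have $c\le|\nabla\varphi|\le C$, $|\nabla^2\varphi|\le Ch$, $|\nabla^3\varphi|\le Ch^2$, and
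$$\nabla^2\varphi(\xi,\xi)+\nabla^2\varphi(\nabla\varphi,\nabla\varphi)\ge\gamma h\quad\text{whenever }\xi\perp\nabla\varphi,\ |\xi|=|\nabla\varphi|.$$

**(H2)** $\partial_d\varphi\ge\gamma$ on $\operatorname{supp}w\cap\{x_d\le h^{-1/2}\}$.

**Proposition 9.** *Let $\Omega$ be a rough half-space and let $w\in H^1_0(\Omega_\varepsilon)$ have compact support. Assume (H1), (H2) and $\varepsilon+h\le c\gamma^{14}$. Then*
$$\|w\|_{H^1}\lesssim\gamma^{-7}h^{-1/2}\|P_{\nabla\varphi}w\|_{H^{-1}(\Omega_\varepsilon)}.$$
*For $\Omega=\mathbb R^d$ the same holds without (H2).*

### 5.1 Tools

The next three facts hold both in $\mathbb R^d$ and in $\Omega_\varepsilon$. If $|\chi|+|\nabla\chi|\lesssim1$, Leibniz's rule gives
$$\|P_V(\chi w)-\chi P_{V'}w\|_{H^{-1}}\lesssim\|\nabla\chi\|_{L^\infty}\|w\|_{H^1(\operatorname{supp}\nabla\chi)}+\sup_{\operatorname{supp}\chi}|V-V'|\;\|w\|_{H^1(\operatorname{supp}\chi)}.\tag{5.1}$$
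For a family of such cutoffs with bounded overlap, writing $g=g_0+\operatorname{div}g_1$ gives
$$\sum_i\|\chi_ig\|_{H^{-1}}^2\lesssim\|g\|_{H^{-1}}^2.\tag{5.2}$$
Finally, Gårding's inequality and the bound $\|w\|\le\|\hat w\|_{L^2(B_K)}+K^{-1}\|\nabla w\|$ give a constant $K$ such that
$$\|w\|_{H^1}\lesssim\|P_Vw\|_{H^{-1}}+\|\hat w\|_{L^2(B_K)}.\tag{5.3}$$

All frequencies $\eta\in\mathbb C^d$ below lie in a fixed ball $\{|\eta|\le K'\}$, and $\varepsilon$ is small. Let $\|\cdot\|_{\rm per}$ denote the root mean square of an $\varepsilon\Gamma$-periodic function.

**Bloch waves.** Let $\Psi_\eta$ be the periodic function of mean $1$ such that
$$\operatorname{mean}\big[A_\varepsilon(\nabla z+i\eta z)\cdot(\nabla\Psi_\eta-i\eta\Psi_\eta)\big]=0$$
for all periodic $z$ of mean zero. For such $z$ we have $\|z\|_{\rm per}\lesssim\varepsilon\|\nabla z\|_{\rm per}$. Hence the problem is coercive for $|\eta|\le2K'$, and its solution is holomorphic in $\eta$. Let $\lambda(\eta)$ be the value of the left side at $z=1$.

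By the same Poincaré inequality,
$$\operatorname{mean}[A_\varepsilon\nabla z\cdot(\nabla\Psi_\eta-i\eta)]=O(\varepsilon)\|\nabla z\|_{\rm per}.$$
So $\nabla\Psi_\eta=-i\eta_j(\nabla\Phi_j^*)(\cdot/\varepsilon)+O(\varepsilon)$ in mean square, where $\Phi^*$ is the corrector of $L^*$. Therefore
$$\|\Psi_\eta-1\|_{\rm per}\lesssim\varepsilon,\qquad\|\nabla\Psi_\eta\|_{\rm per}\lesssim1,\qquad|\lambda(\eta)-\eta\cdot\eta|\lesssim\varepsilon.\tag{5.4}$$
By Cauchy's estimates, these bounds persist after one or two $\eta$-derivatives.

Put $\mathbf e_\eta=e^{-i\eta\cdot x}\Psi_\eta$. For compactly supported $v\in H^1(\mathbb R^d)$, periodizing $e^{-i\eta\cdot x}v$ gives the exact identity
$$a_\varepsilon(v,\mathbf e_\eta)=\lambda(\eta)\hat v(\eta).\tag{5.5}$$

**Bessel inequalities.** Let $f\in L^2$ have compact support, and let $\Xi_\xi$ be periodic functions with $\|\Xi_\xi\|_{\rm per}\lesssim1$. Then
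$$\int_{|\xi|\le K'}\Big|\int fe^{-i\xi\cdot x}\Xi_\xi\,dx\Big|^2d\xi\lesssim\begin{cases}\|f\|^2&\text{always},\\ \varepsilon\|f\|^2&\text{if }\operatorname{supp}f\subset\{|x_d|\le\varepsilon\}.\end{cases}\tag{5.6}$$

To prove this, let $f^\sharp(\xi)$ be the periodization of $fe^{-i\xi\cdot x}$, multiplied by the cell volume. The inner integral is at most $C\|f^\sharp(\xi)\|_{\rm per}$. Parseval's identity for Fourier series gives
$$\int_{[-c/\varepsilon,c/\varepsilon]^d}\|f^\sharp(\xi)\|_{\rm per}^2\,d\xi\lesssim\|f\|^2,$$
which is the first case. Since $\partial_{\xi_d}f^\sharp=-i(x_df)^\sharp$, the Sobolev inequality on $[-c/\varepsilon,c/\varepsilon]$ gives
$$\sup_{\xi_d}\int\|f^\sharp(\xi',\xi_d)\|_{\rm per}^2\,d\xi'\lesssim\varepsilon\|f\|^2+\varepsilon^{-1}\|x_df\|^2,$$
with $\xi$ in the same cube. This is the second case.

It follows that if also $\|\nabla\Xi_\xi\|_{\rm per}\lesssim1$, then for compactly supported $g$,
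$$\|\langle g,e^{-i\xi\cdot x}\Xi_\xi\rangle\|_{L^2(|\xi|\le K')}\lesssim\|g\|_{H^{-1}(\mathbb R^d)}.\tag{5.7}$$

### 5.2 The interior estimate

**Lemma 10.** *Let $w\in H^1(\mathbb R^d)$ have compact support. If (H1) holds and $\varepsilon+h^{1/3}\le c\gamma$, then*
$$(\gamma h)^{1/2}\|w\|_{H^1}\lesssim G:=\|P_{\nabla\varphi}w\|_{H^{-1}(\mathbb R^d)}.$$

*Proof.* Use a partition of unity with supports of diameter at most $\ell/2$. By (5.1) and (5.2), localization adds $Ch^{4/3}\|w\|_{H^1}^2$ to $G^2$, and this can be absorbed. After a translation we may thus assume that $\operatorname{supp}w\subset B_\ell$ and that (H1) holds on $B_\ell$. Put
$$\zeta=\nabla\varphi(0),\quad\mathsf M=\nabla^2\varphi(0),\quad w_j=(\mathsf Mx)_jw,\quad\mathcal E=G+h^{2/3}\|w\|_{H^1}.$$

*Reduction to a first-order operator.* On $B_\ell$ we have $\nabla\varphi=\zeta+\mathsf Mx+O(h^{2/3})$ and $|\mathsf Mx|\lesssim h^{1/3}$. The operator $P_V$ is quadratic in $V$. Expanding it, and using (5.1), we get
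$$\Big\|P_\zeta w+\sum_j(\partial_{\zeta_j}P_\zeta)w_j\Big\|_{H^{-1}}+\sum_j\|P_\zeta w_j\|_{H^{-1}}\lesssim\mathcal E.\tag{5.8}$$

Let $\eta=\xi+i\zeta$ and $p(\xi)=\lambda(\eta)$. For compactly supported $f\in H^1$, (5.5) says that $\langle P_\zeta f,e^{-i\xi\cdot x}\Psi_\eta\rangle=p\hat f$. Differentiating in $\zeta_j$,
$$\langle(\partial_{\zeta_j}P_\zeta)f,e^{-i\xi\cdot x}\Psi_\eta\rangle=i(\partial_jp)\hat f-i\langle P_\zeta f,e^{-i\xi\cdot x}\partial_{\eta_j}\Psi_\eta\rangle.$$
Also $\hat w_j=i(\mathsf M\nabla\hat w)_j$. Put $b=\mathsf M\nabla p$ and $X=b\cdot\nabla_\xi$. Then (5.7) and (5.8) give
$$\|(p-X)\hat w\|_{L^2(B_{2K})}\lesssim\mathcal E.$$

Now let $f$ be $\hat w$ times a cutoff that equals $1$ on $B_K$ and is supported in $B_{2K}$. We have $|b|+|\nabla b|\lesssim h$ and $\|\nabla f\|\lesssim\ell\|w\|$. Hence
$$\|(p-X)f\|\lesssim\mathcal E,\qquad\|pf\|\lesssim\mathcal E+h^{1/3}\|w\|.$$

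*The commutator.* With $\bar X=\bar b\cdot\nabla_\xi$, integration by parts gives
$$\|(p-X)f\|^2-\|(\bar p+\bar X)f\|^2=2\operatorname{Re}\int\operatorname{div}(\bar pb)|f|^2-\int\partial_j(b_j\bar b_k-\bar b_jb_k)\,f\,\partial_k\bar f.$$
The last integral is $O(h^2\ell)\|w\|^2=O(h^{4/3})\|w\|^2$.

Since $\eta\cdot\eta=|\xi|^2-|\zeta|^2+2i\xi\cdot\zeta$ and $|\zeta|\ge c$, each $\xi\in B_{2K}$ lies within $C|\eta\cdot\eta|$ of the set $\{\xi\perp\zeta,\ |\xi|=|\zeta|\}$. So (5.4) and (H1) give
$$\operatorname{Re}\operatorname{div}(\bar pb)=4(\mathsf M\xi\cdot\xi+\mathsf M\zeta\cdot\zeta)+O(h|p|+h\varepsilon)\ge4\gamma h-Ch(|p|+\varepsilon).$$
Therefore
$$\gamma h\|f\|^2\lesssim\mathcal E^2+h\|pf\|\,\|f\|+(h^{4/3}+h\varepsilon)\|w\|^2\lesssim G^2+(h^{4/3}+h\varepsilon)\|w\|_{H^1}^2.$$
Apply (5.3) and absorb the last term. ∎

### 5.3 Linear weights at the rough boundary

**Lemma 11.** *Let $\Omega$ be a rough half-space. Let $|\zeta|\lesssim1$, $\zeta_d\ge0$, $0<\theta\le1$ and $\varepsilon\le c\theta^4$. Every compactly supported $w\in H^1_0(\Omega_\varepsilon)$ satisfies*
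$$\|w\|_{H^1}\lesssim\theta^{-3}G,\qquad G:=\|e^{\theta x_d}P_\zeta w\|_{H^{-1}(\Omega_\varepsilon)}.$$

*Proof.* The boundary contributes a term to (5.5) that is almost independent of the normal frequency. We will determine it by evaluating at a zero of $\lambda$.

Let $v=e^{-\zeta\cdot x}w$ and $\mathcal E=G+\|w\|_{H^1}$. For $z\in H^1_0(\Omega_\varepsilon)$ write
$$a_\varepsilon(v,z)=f(z):=\int(f_0z+f_1\cdot\nabla z).$$
Here $f_0,f_1$ have compact support in $\{x_d\ge-\varepsilon\}$, and $\|e^{\zeta\cdot x+\theta x_d}(f_0,f_1)\|\lesssim G$.

Let $\chi(x_d)$ equal $1$ for $x_d\le\varepsilon/2$ and $0$ for $x_d\ge\varepsilon$, with $|\chi'|\lesssim1/\varepsilon$. Then $(1-\chi)\mathbf e_\eta$ is an admissible test function. So (5.5) gives $\lambda\hat v=I+J$, where
$$I=f(\mathbf e_\eta),\qquad J=a_\varepsilon(v,\chi\mathbf e_\eta)-f(\chi\mathbf e_\eta)=\int(\varepsilon^{-1}\mu_0\mathbf e_\eta+\mu_1\cdot\nabla\mathbf e_\eta).$$
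The functions $\mu_0,\mu_1$ do not depend on $\eta$. They are supported in $\{|x_d|\le\varepsilon\}$ and satisfy $\|e^{\zeta\cdot x}\mu_i\|\lesssim\mathcal E$.

Take $\eta=(\eta',t)$, with $\eta'=\xi'+i\zeta'$, $|\xi'|\le K$ and $t\in\mathbb C$. Define
$$\mathcal D=\{|t|\le K+|\zeta|+1,\ \operatorname{Im}t\le\zeta_d+\theta/2\},\qquad I^*(\xi')=\sup_{\mathcal D}|I|,\qquad J^*(\xi')=\sup_{\mathcal D}|\partial_tJ|.$$
For fixed bounded $\operatorname{Im}t\le\zeta_d+\theta$, the first case of (5.6) bounds $I$ by $CG$ in $L^2(d\xi'\,d\operatorname{Re}t)$ on bounded sets.

Next, $\partial_t\mathbf e_\eta=e^{-i\eta\cdot x}(-ix_d\Psi_\eta+\partial_t\Psi_\eta)$. The factor $\varepsilon^{-1}$ in $\partial_tJ$ is therefore compensated, either by $|x_d|\le\varepsilon$ or by $\|\partial_t\Psi_\eta\|_{\rm per}\lesssim\varepsilon$. For each bounded $\operatorname{Im}t$, the second case of (5.6) bounds $\partial_tJ$ by $C\varepsilon^{1/2}\mathcal E$ in the same norm.

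The mean value inequality in $t$, on discs of radius $\theta/2$ and $1$ respectively, now gives
$$\|I^*\|_{L^2(|\xi'|\le K)}\lesssim\theta^{-1}G,\qquad\|J^*\|_{L^2(|\xi'|\le K)}\lesssim\varepsilon^{1/2}\mathcal E.$$

Write $\eta\cdot\eta=(t-t_0)(t+t_0)$ with $\operatorname{Im}t_0\le0$. Around any point, one of the three circles of radii $\theta/6,\theta/3,\theta/2$ stays at distance at least $\theta/12$ from both $\pm t_0$. On that circle, (5.4) gives $|\lambda-\eta\cdot\eta|\le\frac12|\eta\cdot\eta|$, and so $|\lambda|\gtrsim\theta^2$.

Choose the centre $t_0$. By Rouché's theorem, $\lambda(\eta',\cdot)$ has a zero in $\mathcal D$, and there $I+J=0$. Since $\mathcal D$ is convex and bounded, $|I+J|\lesssim I^*+J^*$ on all of $\mathcal D$.

Next choose the centre $\xi_d+i\zeta_d$, where $|\xi|\le K$. The maximum principle for the entire function $\hat v(\eta',\cdot)$ gives
$$|\hat w(\xi)|=|\hat v(\xi+i\zeta)|\lesssim\theta^{-2}(I^*+J^*)(\xi').$$
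By (5.3), $\|w\|_{H^1}\lesssim\theta^{-3}G+\theta^{-2}\varepsilon^{1/2}\mathcal E$. Absorb the last term. ∎

### 5.4 Proof of Proposition 9

For $\Omega=\mathbb R^d$, apply Lemma 10. Otherwise put $G=\|P_{\nabla\varphi}w\|_{H^{-1}(\Omega_\varepsilon)}$, $\theta=\gamma/2$ and $w^{(j)}=e^{-j\theta x_d}w$. We claim that
$$\|w^{(j+1)}\|_{H^1}\lesssim\gamma^{-3}\big(G+h^{1/2}\|w^{(j)}\|_{H^1}\big),\qquad j=0,1.\tag{5.9}$$
Take a partition of unity $\chi_i$ with supports of diameter at most $h^{-1/2}$ and with $|\nabla\chi_i|\lesssim h^{1/2}$.

If $\chi_iw$ is supported in $\{x_d>h^{-1/2}\}$, then $e^{-\theta x_d}\le h^{1/2}/\theta$ on its support. So $\|\chi_iw^{(j+1)}\|_{H^1}\lesssim\gamma^{-1}h^{1/2}\|\chi_iw^{(j)}\|_{H^1}$.

Otherwise pick $y\in\operatorname{supp}(\chi_iw)$ with $y_d\le h^{-1/2}$. By (H2), the vector $\zeta=\nabla\varphi(y)-(j+1)\theta e_d$ has $\zeta_d\ge0$. Lemma 11 and (5.1) give
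$$\gamma^3\|\chi_iw^{(j+1)}\|_{H^1}\lesssim\|P_{\zeta+\theta e_d}(\chi_iw^{(j)})\|_{H^{-1}}\lesssim\|\chi_ie^{-j\theta x_d}P_{\nabla\varphi}w\|_{H^{-1}}+h^{1/2}\|w^{(j)}\|_{H^1(\operatorname{supp}\chi_i)}.$$
Summing the squares with (5.2) proves (5.9).

Using (5.9) twice, we find $\|w\|_{H^1(x_d<2)}\lesssim\gamma^{-6}(G+h\|w\|_{H^1})$. Apply Lemma 10 to $\chi(x_d)w$, where $\chi=0$ for $x_d\le1$ and $\chi=1$ for $x_d\ge2$. This gives
$$(\gamma h)^{1/2}\|w\|_{H^1}\lesssim G+\|w\|_{H^1(x_d<2)}\lesssim\gamma^{-6}(G+h\|w\|_{H^1}).$$
Since $h\le c\gamma^{14}$, the last term can be absorbed. ∎

## 6. End of the proof of Theorem 4

**Proposition 12.** *Let $N=1$, $\varsigma=\pm1$ and $\tau\ge C$. Let $v\in H^1_0(\Omega)$ have source $F$ and support in $B_{\tau^{10}}$, where $\Omega$ is a rough half-space. If $\varsigma=-1$, assume that $v=0$ on $B_{C_1\tau}$ for a suitable constant $C_1$, and allow also $\Omega=\mathbb R^d$. Then*
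$$\|\max(|x|,\tau)^{\varsigma\tau}Dv\|\le C^\tau\|\max(|x|,\tau)^{\varsigma\tau}F\|.$$

*Proof.* Put $\rho=C_1\tau$. Let $x_*=-2\rho e_d$ if $\varsigma=1$, and $x_*=0$ if $\varsigma=-1$. Set
$$r=|x-x_*|,\qquad\omega=(x-x_*)/r,\qquad t=4+\log(r/\rho).$$
On $\operatorname{supp}v$ we have $r\ge\rho$. On $\Omega\cap\{r\ge\rho/2\}$, $r$ is comparable to $\max(|x|,\tau)$, and hence $\langle x\rangle^{-1}\lesssim\tau/r$. For $r\ge\rho/4$, where $t>2$, define
$$\varphi=\tau\big(f(t)+\delta t^{-3}\omega_d\big),\qquad f(t)=\varsigma t+t^{-1}.$$
Here $\delta>0$ is a small constant.

*Convexity.* Let $e,e'$ be orthonormal, and let $\pi$ be the projection onto their span. The Hessian of $x\mapsto f(t)$ satisfies
$$r^2\big(\nabla^2f(e,e)+\nabla^2f(e',e')\big)=2t^{-3}|\pi\omega|^2+2f'(t)(1-|\pi\omega|^2).$$
For $k\le3$, the $k$-th derivatives of $\delta t^{-3}\omega_d$ are $O(\delta t^{-3}r^{-k})$. So if $e=\nabla\varphi/|\nabla\varphi|$, then $1-|\pi\omega|^2\lesssim\delta^2t^{-6}$. For small $\delta$ it follows that
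$$\nabla^2\varphi(e,e)+\nabla^2\varphi(e',e')\ge\tau r^{-2}t^{-3}.$$

*Sign at the boundary.* We have
$$\tau^{-1}r\,\partial_d\varphi=\omega_d\big(f'(t)-3\delta t^{-4}\omega_d\big)+\delta t^{-3}(1-\omega_d^2).$$
If $\varsigma=1$, then $\omega_d>0$ on $\bar\Omega$, and this expression is at least $\delta t^{-3}$. If $\varsigma=-1$, it is at least $\delta t^{-3}/2$ at points of $\operatorname{supp}v$ with $|\omega_d|\lesssim\tau^{-1/2}$, because $t\lesssim\log\tau$ there.

*Localization.* Take a partition of unity $\chi_R(r)$ on $\{r\ge\rho\}$, indexed by $R=2^j\rho$ with $j\ge0$. Let $\chi_R$ be supported in $U_R=\{R/2<r<2R\}$. In the variable $\tau x/R$, the preceding computations verify (H1), and (H2) when it is needed, for $e^\varphi\chi_Rv$. The parameters are
$$\varepsilon=\tau/R,\qquad h=1/\tau,\qquad\gamma=c\,(4+\log(R/\rho))^{-3}.$$
Choose first $C_1$ and then $\tau$ large. Then $\varepsilon+h\le c\gamma^{14}$ for all $\rho\le R\lesssim\tau^{10}$.

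Put $\mathcal N(v)=e^\varphi(|\nabla v|+\tau|v|/r)$. Proposition 9 and (5.1), scaled back, give
$$\|\mathcal N(\chi_Rv)\|\lesssim(\log\tau)^{21}\tau^{1/2}\Big(\|e^\varphi F\|_{L^2(\Omega\cap U_R)}+\tau^{-1}\|\mathcal N(v)\|_{L^2(U_R)}\Big).$$
Sum the squares and absorb the last term. We obtain
$$\|e^\varphi Dv\|\lesssim\|\mathcal N(v)\|\lesssim\tau\|e^\varphi F\|_{L^2(\Omega\cap\{r>\rho/2\})}.$$
On this set, $\rho^{\varsigma\tau}e^\varphi$ and $\max(|x|,\tau)^{\varsigma\tau}$ agree up to a factor $C^\tau$. ∎

**Proof of Theorem 4 for $N=1$ and large $S=|s|$.** Put $Z=\max(|x|,S)$. It suffices to treat the weight $Z^s$. Set
$$R'=S^8\ge R_s,\qquad R''=S^9,\qquad Y=[Z^sF]_1.$$
Let $\alpha'$ and $\alpha''$ be the $L^2$ norms of $Z^sDv$ on $\{R'<|x|<2R'\}$ and on $\{R''<|x|<2R''\}$.

Cut $v$ off inside the first annulus. Proposition 8 gives
$$\alpha''+[Z^sDv\,1_{\{|x|>2R'\}}]_\infty\le C^S(Y+\alpha').\tag{6.1}$$

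Let $\nu=bS/\log S$, where the constant $b$ is chosen below. For $S$ large depending on $b$, we have $\nu\le S/2$. Cut $v$ off outside the second annulus, and apply Proposition 12 with $\varsigma\tau=s-\nu$:
$$\|Z^{s-\nu}Dv\|_{L^2(B_{R''})}\le C^S\big(Y+(R'')^{-\nu}\alpha''\big).\tag{6.2}$$

Since $(R'/R'')^\nu=e^{-bS}$, the two inequalities imply
$$\alpha''\le C_2^S\big((R')^\nu Y+e^{-bS}\alpha''\big),$$
with $C_2$ independent of $b$. Choose $b=\log(2C_2)$ and absorb. As $(R'')^\nu=e^{9bS}$, we get $\alpha''\le C^SY$.

Now (6.2) bounds $Z^sDv$ on $B_{R''}$ by $C^SY$, and (6.1) bounds it on the remaining annuli. ∎

## 7. Proofs of Theorems 1 and 3

### 7.1 Solvability with prescribed growth

**Lemma 13.** *Let $\Omega$ be a rough half-space, $\sigma\ge1/2$ and $s=\sigma-1+d/2$. Let $W$ be as in Theorem 4(a). If $[G/W]_1<\infty$, there is $w\in H^1_{0,\rm loc}(\Omega)$ with source $G$ such that*
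$$\|w\|_r\le C^{\sigma+1}r^\sigma[G/W]_1\qquad(r\ge\rho(s)/d).$$

*Proof.* Consider the compactly supported $F$ that are $L^*$-sources of some compactly supported $v\in H^1_0(\Omega)$. By (2.1), $F$ determines $v$. By Theorem 4(a) for $L^*$, the functional $F\mapsto\int G\cdot Dv$ is bounded by $C^{s+1}[G/W]_1[WF]_1$. Hahn–Banach gives a function $Z$ such that, for all these $F$,
$$\int F\cdot Z=\int G\cdot Dv,\qquad[Z/W]_\infty\le C^{s+1}[G/W]_1.$$

In particular, $Z$ annihilates every compactly supported source of $0$. Taking $F=(\Theta,\langle x\rangle\operatorname{div}\Theta)$ with $\Theta\in C_c^\infty(\mathbb R^d)$ shows that $Z=Dw$ for some $w\in H^1_{\rm loc}(\mathbb R^d)$.

To check the boundary condition, let $\chi\in C_c^\infty(\mathbb R^d)$. Write $D(\chi z)=M_\chi Dz$, where $M_\chi$ is a bounded, compactly supported matrix. If $F\in L^2$ is orthogonal to $D\,C_c^\infty(\Omega)$, then $M_\chi^TF$ is a source of $0$. Hence $F\perp D(\chi w)$. Thus $D(\chi w)$ lies in the $L^2$ closure of $D\,C_c^\infty(\Omega)$. Multiplying the approximants by a further cutoff gives $\chi w\in H^1_0(\Omega)$.

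Taking $v\in C_c^\infty(\Omega)$ and $F=(A^T\nabla v,0)$ shows that $G$ is a source of $w$. Finally, $\|w\|_r\lesssim r^{1-d/2}\|Dw\|_{L^2(B_r)}$, and
$$\sum_{2^j\le2r}\max(2^j,\rho(s))^s\le C^{s+1}r^s.$$
This gives the stated bound. ∎

### 7.2 The spaces $\mathcal H_m$

In this subsection constants may depend on $u$ and on the exponents. Say that $u$ has *growth $\sigma$* if $\|u\|_r=O(r^\sigma)$ as $r\to\infty$. A *flat polynomial* is a flat solution that is polynomial in $H$.

The matrix $\bar A^{dd}$ is invertible. Hence $p\mapsto\partial_dp(\cdot,0)$ identifies flat polynomials of degree at most $m$ with $\mathbb R^N$-valued polynomials on $\mathbb R^{d-1}$ of degree at most $m-1$. This space has dimension $N\binom{m+d-2}{d-1}$.

**Claim.** *If a global solution $u$ has growth $\sigma\in\mathbb R$, then $u-p$ has growth $\sigma-\frac14$ for some flat polynomial $p$ of degree at most $\sigma$. If $\sigma<1$, then $p=0$.*

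To prove it, fix a noninteger $\mu\in[\sigma-\frac12,\sigma-\frac14]$. Lemma 6 gives flat solutions $\bar u_j$ in $B_{2^j}$ with $\|u-\bar u_j\|_{2^j}=O(2^{j\mu})$. Let $p_j$ be the part of degree less than $\mu$ in the Taylor series of $\bar u_j$ at $0$. Let $k>\mu$ be the least nonnegative integer exceeding $\mu$.

Apply (3.1) to $\bar u_{j+1}-\bar u_j$. Its Taylor coefficients of order $i<\mu$ are $O(2^{j(\mu-i)})$. Summing over $j<J$ gives $|p_J|=O(2^{J\mu})$ on $B_{2^J}$. For $j\ge J$, its Taylor remainder on $B_{2^{J-1}}$ is $O(2^{j\mu}2^{(J-j)k})$, and these bounds sum to $O(2^{J\mu})$.

So $\bar u_j-p_j$ converges to a global flat solution $p$, and $u-p$ has growth $\mu$. Then $p$ has growth $\sigma$. By (3.1) it is a flat polynomial of degree at most $\sigma$. This proves the claim.

Iterating the claim shows that
$$\text{every global solution of growth }\sigma<m+1\text{ lies in }\mathcal H_m.\tag{7.1}$$
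If $\sigma<1$, the iteration continues to arbitrarily negative exponents. Hence $\mathcal H_0=\{0\}$.

For $m\ge1$, map $u\in\mathcal H_m$ to the homogeneous part of degree $m$ of $p$. This map is well defined and linear, and by (7.1) its kernel is $\mathcal H_{m-1}$.

It is also onto. Let $p$ be a homogeneous flat polynomial of degree $m$. By Lemma 5, $Tp$ has a source $(E,0)$ with $\|E\|_{L^2(B_r)}=O(r^{m-3/2+d/2})$. Lemma 13 with $\sigma=m-\frac14$ gives $w$ of growth $m-\frac14$ with the same source. By (3.2), $Tp-w$ lies in $\mathcal H_m$ and has leading part $p$.

The dimension formula follows by induction on $m$.

### 7.3 Proof of Theorem 1

We may assume $R\ge\rho_m$. Let $\chi$ equal $1$ on $B_{R/2}$ and be supported in $B_{3R/4}$. By the cutoff rule and Caccioppoli's inequality, $\chi u$ has a source $G$ supported in $\{R/2\le|x|\le R\}$ with $\|G\|\lesssim R^{d/2-1}\|u\|_R$.

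For $\sigma\in[m+\frac12,m+1)$, Lemma 13 gives $w_\sigma$ with source $G$ and
$$\|w_\sigma\|_r\le C^{m+1}(r/R)^\sigma\|u\|_R\qquad(r\ge\rho_m).$$
The constant is independent of $\sigma$. By (7.1), $\psi_\sigma=\chi u-w_\sigma$ lies in $\mathcal H_m$.

The $\psi_\sigma$ are bounded in $L^2_{\rm loc}$, and $\mathcal H_m$ is finite dimensional. So they converge to some $\psi\in\mathcal H_m$ along a sequence $\sigma\uparrow m+1$. We have $u-\psi_\sigma=w_\sigma+(1-\chi)u$, and the last term vanishes on $B_{R/2}$. Passing to the limit gives (1.2).

Finally, suppose $R^{-m-1}\|u\|_R\to0$ along a sequence $R\to\infty$. By (1.2), $u$ is an $L^2_{\rm loc}$ limit of elements of $\mathcal H_m$. Hence $u\in\mathcal H_m$. ∎

### 7.4 Proof of Theorem 3

We first show that, for $\sigma\ge1$ and $C\sigma\le r\le t\le R$,
$$t^{-\sigma}\|u\|_t\le C_3^\sigma\big(r^{-\sigma}\|u\|_r+R^{-\sigma}\|u\|_R\big).\tag{7.2}$$
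This is trivial if $t\ge R/4$. Otherwise let $\chi$ equal $1$ on $\{r/2\le|x|\le R/4\}$ and be supported in $\{r/4\le|x|\le R/2\}$. Apply Theorem 4(b) to $\chi u$ with $s=1-d/2-\sigma$. By Caccioppoli's inequality, $[WF]_1$ is at most $C^\sigma$ times the bracket in (7.2). Summing over the dyadic annuli that meet $B_t\setminus B_r$ gives (7.2).

Now take $\sigma=\log M$ and $\vartheta=(2eC_3)^{-1}$. If $r\le\vartheta R$, then (7.2) with $t=\vartheta R$ and the hypothesis give
$$R^{-\sigma}\|u\|_R\le r^{-\sigma}\|u\|_r.$$
Then (7.2) with $t=2r$ gives $\|u\|_{2r}\le2(2C_3)^\sigma\|u\|_r\le M^C\|u\|_r$.

If $r\ge\vartheta R$, then directly $\|u\|_{2r}\lesssim\|u\|_R\lesssim M\|u\|_r$. ∎

## 8. Proof of Theorem 2

The iteration follows the excess-decay scheme of [Z]. The gain comes from an approximation error that is linear in the flatness.

**Step 1: a linear rate.** Let $\Omega$ first be a rough half-space, and let $r$ be large. Cover $\Pi^+\cap B_{r/2}$ by $O(r^{d-1})$ balls of bounded radius centred on $\partial H\cap B_{r/2}$. On each ball, Theorem 1 with $m=0$ and Caccioppoli's inequality bound the $L^2$ norm of $\nabla u$ by $C\|u\|_r/r$. So Lemma 6 improves to
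$$\|u-\bar u\|_{r/8}\lesssim r^{-1}\|u\|_r.\tag{8.1}$$

Now let $\Omega$ be arbitrary and $1\le t\le R$. Put $b=\beta(t)+1/t$ and choose $n$ as in (1.3). We claim that there is a solution $\bar u$ in $B_{t/16}$ for the pair $(\bar L,\{x\cdot n>0\})$ such that
$$\|u-\bar u\|_{t/16}\lesssim b\|u\|_t.\tag{8.2}$$

If $b\ge c$, take $\bar u=0$. Otherwise replace $\Omega$ by $(\Omega\cap B_t)\cup\{x\cdot n>bt\}$, which changes nothing in $B_t$. In the variable $(x-btn)/\lceil2bt\rceil$, this set is a rough half-space. The coefficients are still $\mathbb Z^d$-periodic, with the same $\bar A$.

Apply (8.1) on the ball $B_{t/2}(btn)$, whose rescaled radius is at least $1/(6b)$. It gives $\bar u$ with $\|u(\cdot+btn)-\bar u\|_{t/16}\lesssim b\|u\|_t$. Removing the translation costs at most $Cbt\|\nabla u\|_{t/2}\lesssim b\|u\|_t$. This proves (8.2).

**Step 2: iteration.** Let $\theta>0$ be small, and consider the radii $t_k=\theta^kR\ge1$. Let $b_k,n_k,\bar u_k$ be as in Step 1 at $t=t_k$. Put
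$$l_k(x)=(x\cdot n_k)_+,\qquad\delta_k=b_k+b_{k+1},\qquad U_k=\|u\|_{t_k}/t_k,$$
and
$$E_k=\min_{a\in\mathbb R^N}\|u-al_k\|_{t_k}/t_k.$$
Let $a_k$ be the minimizer. Then $U_k$ is comparable to $|a_k|+E_k$.

Test (1.3) at both scales, at the point of length $t_{k+1}/2$ in the direction $n_k-n_{k+1}$. This gives $|n_k-n_{k+1}|\le4\delta_k/\theta$.

Apply (3.1) to $\bar u_k-a_kl_k$ and use (8.2). We obtain $a'\in\mathbb R^N$ with
$$|a'-a_k|\lesssim E_k+b_kU_k,\qquad\|\bar u_k-a'l_k\|_{t_{k+1}}\lesssim\theta^2t_k(E_k+b_kU_k).$$
Consequently
$$\|u-a'l_{k+1}\|_{t_{k+1}}/t_{k+1}\le C\theta E_k+C(\theta)\delta_kU_k.$$
The left side bounds both $E_{k+1}$ and $c|a_{k+1}-a'|$. Fixing $\theta$ small, we get
$$E_{k+1}\le\tfrac12E_k+C\delta_kU_k,\qquad|a_{k+1}|\le|a_k|+C_4E_k+C\delta_kU_k.$$
So $Z_k=|a_k|+2C_4E_k$ satisfies $Z_{k+1}\le(1+C\delta_k)Z_k$. Hence
$$U_k\lesssim\exp\Big(C\sum_{j\le k}b_j\Big)U_0.$$

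Since $t\beta(t)$ is nondecreasing, $\sum_{j\le k}b_j\lesssim1+\int_{t_k}^R\beta(t)\,dt/t$. Choosing the largest $k$ with $t_k\ge r$ bounds $\|u\|_r/r$ as claimed. Caccioppoli's inequality bounds $\|\nabla u\|_{r/2}$. ∎
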